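# An Organising Centre for Bistability and Chaos in the Mackey–Glass Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every sufficiently large Hill exponent, the Mackey–Glass equation has a cusp bifurcation of periodic orbits, bistability between periodic orbits, and bistability between a periodic orbit and a strange attractor with an SRB measure. We also obtain two kinds of crisis, as well as fold-flip and torus points. These phenomena had been observed numerically. We show that they all emanate from one parameter point of moderate size, $(\beta/\gamma,\gamma\tau)\approx(2.376,1.026)$, where a periodic orbit of the discontinuous limiting equation has a codimension-two grazing. Near this point one rescaling of the Poincaré map converges to $z\mapsto a-b\exp(z-e^z)$, and another converges to the Hénon family. The proofs are analytical.

## 1. Introduction

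The Mackey–Glass equation [17]
$$
\dot u(t)=-\gamma u(t)+\beta f(u(t-\tau)),\qquad f(u)=\frac{\theta^nu}{\theta^n+u^n},\tag{1}
$$
is a scalar delay differential equation that models the regulation of blood cell numbers. After rescaling we take $\gamma=\theta=1$, and we write $p=(\beta,\tau)$.

Duruisseaux and Humphries [9] applied numerical continuation to (1) with $\beta=2$ and moderate delays. Their bifurcation diagram is organised by a cusp of periodic orbits near $(n,\tau)=(15.16,1.1)$. Between the two fold curves there are two stable periodic orbits. One of them gives way to a chaotic attractor, which is destroyed either in a boundary crisis or by a fold occurring on it. They also found fold-flip and torus points.

Much less has been proved. Stable periodic orbits were validated by Szczelina and Zgliczyński [24]. They were obtained for large $n$ by Bartha, Krisztin and Vígh [1] and by Krisztin [14]. Recently Hénot, Lessard and Mireles James [12] gave a computer-assisted proof of a transverse homoclinic orbit, and hence of symbolic dynamics, near $(\beta,\tau,n)=(2,1.827,9.65)$. Their theorem does not assert that the chaotic set attracts. To our knowledge the cusp, the crises, the fold-flip point and the coexistence of periodic and chaotic attractors described in [9] have not been established. We prove the following.

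**Theorem 1.** *There is a point $p_*\in[2.376,2.377]\times[1.0253,1.0273]$ such that, for any neighbourhood of $p_*$ and every sufficiently large $n$, the neighbourhood contains:*

*(a) a nondegenerate, generically unfolded cusp of periodic orbits, next to which two exponentially stable periodic orbits coexist;*

*(b) a line segment with a subset of positive length on which an exponentially stable periodic orbit coexists with a strange attractor carrying an SRB measure;*

*(c) paths along which an attracting set of positive entropy is destroyed in a boundary crisis, or at a fold of periodic orbits, in the sense of Theorem 7;*

*(d) a point where a periodic orbit has nontrivial Floquet multipliers $+1$ and $-1$, and points where a periodic orbit has a non-real pair of multipliers on the unit circle.*

The theorem concerns $\beta$ near $2.376$, whereas [9] fixes $\beta=2$, and our lower bound on $n$ is not explicit. Thus we prove that the phenomena occur in (1) at moderate delay and identify a common cause, but we do not validate the particular points computed in [9].

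We start, as in [1, 14], from the fact that the limiting equation $n=\infty$ forgets its history when the solution stays above $1$ for a delay interval. Loss of memory also underlies the construction of chaos for step-like feedback in [11]. Grazing bifurcations go back to Nordmark [20], and the fold created by smoothing a planar grazing is analysed in [13]. Rescaling a return map to a quadratic family is a standard device in homoclinic bifurcation theory [21]. The new ingredients are the codimension-two point and its two limiting families.

In Section 2 we locate $p_*$. In Section 3 we reduce the Poincaré map to an explicit planar map and collect the perturbation results that we need. Section 4.1 derives the one-dimensional limit, which gives the cusp and the crises in Section 4.2. Section 4.3 derives the Hénon limit, which gives strange attractors in Section 4.4 and fold-flip and torus points in Section 4.5. Section 5 contains our conclusions.

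## 2. Mackey–Glass Equation and its Limit

Equation (1) defines a semiflow on $C([-\tau,0],\mathbb R_+)$. As $n\to\infty$, $f(u)$ tends to $u$ for $u<1$ and to $0$ for $u>1$. For $c=(c_1,c_2)$ put
$$
P_1(s)=c_1+\beta s,\qquad P_2(s)=c_2+\beta c_1s+\tfrac12\beta^2s^2,\qquad L_j(s)=\ln P_j(s)-s,
$$
and let
$$
q=e^{-\tau},\qquad c^0(p)=\big(q,\;q(q+\beta\tau)\big).
$$

Suppose that a solution of the limiting equation has $u(0)=1$ and $u>1$ almost everywhere on $[-\tau,0]$. The method of steps gives, with $c=c^0(p)$,
$$
u(s)=e^{-s},\quad u(\tau+s)=e^{L_1(s)}\quad(0\le s\le\tau),\qquad u(2\tau+s)=e^{L_2(s)}\quad(0\le s\le s_1),
$$
where $s_1$ is the first zero of $L_1$. At time $2\tau+s_1$ the feedback switches off and $u$ decays freely.

Let $m$ be the local minimum point of $L_2$, and define the following functions of $(c,p)$:
$$
\mu=L_2(m),\qquad \kappa=\tfrac12L_2''(m),\qquad \vartheta=\ln P_2(s_1)-\tau-m.
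$$
The condition $\mu=0$ says that the minimum at time $2\tau+m$ grazes the level $1$. The condition $\vartheta=0$ says that the free decay reaches $1$ exactly one delay later. At the organising centre both conditions hold.

**Lemma 2.** *There is a point $p_*$ in the rectangle of Theorem 1 such that $\mu=\vartheta=0$ at $(c_*,p_*)$, where $c_*=c^0(p_*)$. At this point $0<\kappa<2.3$, and the matrices*
$$
\mathcal T=\frac{d}{dp}(\mu,\vartheta)(c^0(p),p),\qquad D=\frac{\partial(\mu,\vartheta)}{\partial c}
$$
*satisfy $\det\mathcal T\ne0$ and $\Delta:=\det D>2.7$. Moreover $\nabla_c\mu\cdot(1,q)=1/\beta$.*

*Proof.* Write $P_2=K+P_1^2/2$ with $K=c_2-c_1^2/2$. Within this proof put
$$
P=P_2(m),\qquad d=\beta^2-P,\qquad Q=P_2(s_1)=K+\tfrac12e^{2s_1},\qquad g=\frac{e^{2s_1}}{\beta-e^{s_1}}.
$$
Take $c=c^0(p)$ with $p$ in the rectangle, so that $q\in[0.3579,0.3587]$. The sign changes of $P_2'-P_2$ and $P_1-e^s$ give $m\in[0.031,0.033]$ and $s_1\in[0.676,0.682]$. Hence
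$$
P\in[1.02,1.04],\quad d\in[4.60,4.64],\quad Q\in[2.86,2.90],\quad g\in[9.40,9.83].
$$
Implicit differentiation of $P_2'(m)=P_2(m)$ and $P_1(s_1)=e^{s_1}$ gives, along $c=c^0(p)$,
$$
\begin{aligned}
\mu_\beta&=(\tau q+qm+\beta m^2)/P\in[0.36,0.38],\\
\mu_\tau&=\big(\beta q(1-\tau-m)-2q^2\big)/P\in[-0.31,-0.28],\\
\vartheta_\beta&=(\tau q-s_1g)/Q-(P\mu_\beta-q-2\beta m)/d\in[-2.3,-1.9],\\
\vartheta_\tau&=\big(\beta q(1-\tau)-q^2+qg\big)/Q-1-(P\mu_\tau+\beta q)/d\in[-0.1,0.1].
\end{aligned}
$$
These bounds make $\mu_\beta\vartheta_\tau-\mu_\tau\vartheta_\beta$ negative.

At the midpoint $(2.3765,1.0263)$ we have, to within one unit of the last digit,
$$
q=0.358330,\quad m=0.032046,\quad \ln P=0.032039,\quad s_1=0.67883,\quad \ln Q=1.05838.
$$
Thus $|\mu|<2\cdot10^{-5}$ and $|\vartheta|<2\cdot10^{-4}$ there. By the derivative bounds, $\mu$ has opposite signs on the two edges $\tau=\text{const}$, and $\vartheta$ has opposite signs on the other two. The Poincaré–Miranda theorem gives $p_*$.

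The change of variables $c\mapsto(c_1,K)$ has determinant $1$. In these variables, at $(c_*,p_*)$,
$$
\mu_{c_1}=\frac1\beta,\qquad \mu_K=\frac1P,\qquad \vartheta_{c_1}=\frac1\beta-\frac gQ,\qquad \vartheta_K=\frac1Q-\frac1d.
$$
This gives $\Delta>2.7$. The direction $(1,q)$ is tangent to $K=\text{const}$, which gives the last assertion. Finally $\kappa=d/(2P)<2.3$. ∎

At $p_*$ the function $L_2$ decreases on $[0,m]$. It increases on $[m,\tau]$, since the other root of $P_2'-P_2$ exceeds $1.6$. Also $L_1$ is concave, with $L_1(\tau)=L_2(0)>0$. The limiting solution is therefore periodic, with period $3\tau+m\approx3.11$. It is below $1$ on $(0,\tau+s_1)$, and above $1$ on $(\tau+s_1,3\tau+m)$ except at the grazing time.

## 3. Analytical Methods

Let $S(v)=1/(1+e^{-v})$, so that $f(u)=uS(-n\ln u)$. A quantity is *negligible* if it is $O(n^{-k})$ for every $k$, and *exponentially small* if it is $O(e^{-\eta n})$ for some $\eta>0$. In both cases the bound is also required of all derivatives of order at most three with respect to the state and the parameters. A star denotes a value at $(c_*,p_*)$.

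### 3.1. Planar Return Map

Fix a small $\delta>0$, and then a neighbourhood $\mathcal N$ of $(c_*,p_*)$ that is small in terms of $\delta$. Define
$$
\vartheta_n=\ln\Big(P_2(0.6)+\beta\int_{0.6}^{0.75}P_1\,S(-nL_1)\,ds\Big)-\tau-m.
$$
Since $L_1'>0$ on $[0.6,0.75]$, we can use $L_1$ as the variable of integration. This shows that $\vartheta_n-\vartheta=O(1/n)$, together with all derivatives. For $|r|\le\delta$ put
$$
\begin{aligned}
\ell(r)&=L_2(m+r)=\mu-r+\ln\big(1+r+(\kappa+\tfrac12)r^2\big)=\mu+\kappa r^2+O(r^3),\\
V(r)&=e^{\vartheta_n}+\beta\int_{-\delta}^re^{v+\ell(v)}S(-n\ell(v))\,dv,\qquad \sigma=\ln V(\delta),\\
H(r)&=e^{-\sigma}V(r)\,S\big(n(r-\ln V(r))\big).
\end{aligned}\tag{2}
$$
For large $n$ we have $|\ln V|<\delta/2$ on $\mathcal N$. The planar map is
$$
\Pi_n(c)=c^0(p)+\beta I_0\,(1,q)+\beta^2I_1\,(0,1),\qquad
I_j=\int_{-\delta}^{\delta}(\sigma-r)^j\big(H(r)-\mathbf 1_{r>\sigma}\big)\,dr.\tag{3}
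$$

We next choose coordinates on a Poincaré section. Let $t_0=(2+3\delta)\tau$. On $[t_0-\tau,t_0]$ define $u_c(t)=e^{L_1(t-\tau)}$ for $t\le2\tau$ and $u_c(t)=e^{L_2(t-2\tau)}$ for $t\ge(2+\delta)\tau$. Join the two formulas by a fixed smooth partition of unity in $t/\tau$. Both exceed $1$ on the joining interval.

The section consists of the histories on $[t_0-\tau,t_0]$, close to the limiting orbit, that satisfy
$$
e^{\tau/2}u(3\tau/2)-e^{\tau/4}u(5\tau/4)=\beta\tau/4.\tag{4}
$$
Such a history agrees with exactly one $u_c$ at the three times $5\tau/4$, $3\tau/2$ and $t_0$. Define $\psi$ by
$$
f(u)=f(u_c)+e^{-\sqrt n}\,\psi .
$$
As a function of $t/\tau$, $\psi$ belongs to a fixed Banach space of continuous functions vanishing at three points. Let $\mathcal B$ be its closed unit ball.

The pair $(c,\psi)$ specifies $u(t_0)$ and the delayed term on $[t_0,t_0+\tau]$. Every such pair therefore determines a solution for $t\ge t_0$, whether or not it came from a history. Let $\mathcal R_n$ be the return map to (4) in these coordinates. The usual Poincaré map and $\mathcal R_n$ are the two compositions of the maps "history to pair" and "pair to next history". So their periodic orbits, nonzero multipliers and attractors correspond.

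**Proposition 3.** *For large $n$, the map $\mathcal R_n$ is defined for $(c,p)\in\mathcal N$ and $\psi\in\mathcal B$. It is compact and $C^3$ in $(c,\psi,p)$, and $\mathcal R_n(c,\psi)-(\Pi_n(c),0)$ is negligible.*

*Proof.* *Smoothness.* All comparisons are made at fixed values of $t/\tau$. Each step of the method of steps is a composition with $f$ followed by an integration, and $f^{(j)}=O(n^j)$ on compact subsets of $(0,\infty)$. Over finitely many steps the solution thus depends smoothly on $(c,\psi,p)$, with derivatives bounded by powers of $n$. Negligible changes in the delayed term have negligible effects.

Since $\psi(t_0)=0$, the solution is $C^1$ in time for $t\ge t_0$ and $C^3$ for $t\ge t_0+2\tau$, again with polynomial bounds. The return time is close to $3\tau+m$, so the returning history lies in the latter range.

*One revolution.* If $u\ge1+\eta$ then $f(u)$ is exponentially small, and if $u\le1-\eta$ then $f(u)-u$ is exponentially small. The following identities therefore hold up to negligible errors.

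First, $u(2\tau+s)=e^{L_2(s)}$ from time $t_0$ until $s=0.6$. Integrating across $[0.6,0.75]$ and through the free decay gives $u(3\tau+m-\delta)=e^{\vartheta_n+\delta}$. At time $3\tau+m+r$, with $|r|\le\delta$, the delayed value is $e^{\ell(r)}$. Hence
$$
u(3\tau+m+r)=e^{-r}V(r).
$$
Put $T=3\tau+m+\sigma$, $t=r-\sigma$ and $c^+=\Pi_n(c)$. Then $e^tf(u(T+t))=H(r)$. Two more steps give, for $|r|\le\delta$,
$$
\begin{aligned}
e^tu(T+\tau+t)&=q+\beta\int_{-\delta}^rH(v)\,dv,\\
e^tu(T+2\tau+t)&=q(c_1^++\beta\tau+\beta t)+\beta^2\int_{-\delta}^r(r-v)H(v)\,dv.
\end{aligned}
$$
At $r=\delta$ the two integrals equal $I_0+t$ and $I_1+I_0t+t^2/2$. Between and after these three layers we therefore have
$$
\begin{gathered}
u(T+t)=e^{-t},\quad u(T+\tau+t)=e^{-t}P_1^+(t)\qquad(2\delta\le t\le\tau-2\delta),\\
u(T+2\tau+t)=e^{-t}P_2^+(t)\qquad(2\delta\le t\le0.6),
\end{gathered}\tag{5}
$$
where $P_j^+$ has coefficients $c^+$.

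*The remainder.* For every $\psi\in\mathcal B$, the delayed values on the first arc in (5) exceed $1+\eta$. So $(e^tu(T+t))'$ is exponentially small there, together with its time derivative. On the other two arcs the delayed values lie on the preceding arc and are below $1-\eta$. Integrating successively, we see that (5) holds with *exponentially small* errors once the constants $T$ and $c^+$ are changed by negligible amounts. On the last two arcs this includes three time derivatives.

A time shift by $h$ multiplies the left side of (4) by $e^{-h}$, up to an exponentially small error. The section is thus crossed transversally, and the true return time and the true new value of $c$ require only exponentially small further corrections.

Consequently $f(u)-f(u_{c^+})$ is exponentially small on the returning history. On the second arc this follows from (5). On the rest of the history both functions exceed $1+\eta$. Multiplication by $e^{\sqrt n}$ leaves a negligible quantity. Compactness follows from the Arzelà–Ascoli theorem. ∎

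### 3.2. Perturbation Results

We use three known results.

**(P1)** For a $C^3$ interval map with negative Schwarzian derivative, every periodic orbit that is not hyperbolic repelling attracts a critical point or an endpoint. A compact invariant set without critical points, all of whose periodic orbits are hyperbolic repelling, is uniformly expanding. These are the theorems of Singer and Mañé; see [18].

**(P2)** Suppose a family of maps converges in $C^3$, on bounded sets and jointly in its parameter, to $(x,\psi)\mapsto(F_\alpha(x),0)$, where $F_\alpha$ is a diffeomorphism of the plane. Cut off the perturbation outside a large bounded set of $(x,\alpha)$. The resulting maps have invariant $C^3$ graphs $\psi=h_n(x,\alpha)$, which tend to zero in $C^3$ and attract exponentially with continuous asymptotic phase. This is persistence of the normally attracting manifold $\psi=0$, whose normal derivative vanishes; see [2, 23].

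**(P3)** Let
$$
\mathcal H_{\alpha,J}(X,Y)=(\alpha-X^2+JY,\;X),
$$
and fix a sufficiently small $J>0$. Every family that is sufficiently $C^3$-close to $\mathcal H_{\alpha,J}$ on $[-5,5]^2\times\{1\le\alpha\le3\}$ has a *strange attractor* for a set of $\alpha$ of positive measure. This means a compact invariant set whose basin has nonempty interior and which contains a dense orbit with a positive Lyapunov exponent. It carries an SRB measure. The existence statement is due to Benedicks and Carleson [3] and Mora and Viana [19]. For the measure see [5, 4], and also [6].

We also record a standard shadowing argument.

**Lemma 4.** *Let $K$ be a compact invariant expanding set of a smooth interval map $G$. Any map sufficiently $C^1$-close to $(z,\psi)\mapsto(G(z),0)$ has a nearby compact hyperbolic set that is conjugate to the shift on the bi-infinite $G$-orbits in $K$. The points whose forward orbits stay near $K\times\mathcal B$ form a set with empty interior.*

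*Proof.* Along an orbit $(z_j)$ in $K$, the linearised orbit equation is
$$
(v_j,\psi_j)\mapsto\big(v_{j+1}-G'(z_j)v_j,\;\psi_{j+1}\big).
$$
It has a uniformly bounded inverse on bounded sequences. The contraction principle gives a unique nearby orbit, and hence the conjugacy. Near $K\times\mathcal B$ a narrow cone about the $z$-direction is invariant and uniformly expanded. So no segment in that direction can stay there forever. ∎

## 4. Dynamics and Bifurcations

We use the scales and variables
$$
\varepsilon=(n\kappa_*)^{-1/2},\qquad \Lambda=n\varepsilon,\qquad r=\varepsilon\xi,\qquad y=-n\mu,\qquad \Theta=\vartheta_n/\varepsilon,
$$
and put $\varphi(\xi)=S(y-\xi^2)$. By (2), the near-grazing releases a short pulse $\beta\varphi$ one delay later, just as $u$ is falling through $1$. The variable $y$ sets the size of the pulse and $\Theta$ sets its timing.

### 4.1. A One-Dimensional Limit

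We first let most of the pulse arrive before $u$ reaches $1$, so that only its tail is remembered. A larger pulse has a larger tail, but it also postpones the crossing. These two effects compete and produce the map
$$
G(z)=a-b\,\Gamma(z),\qquad \Gamma(z)=\exp(z-e^z),\qquad b>0.
$$

Define $\Theta_n>0$ by $\Lambda e^{-\Theta_n^2}=4\sqrt\pi\,\Theta_n^2$, so that $\Theta_n^2\sim\frac12\ln n$. Put $y_n=-\ln(2\sqrt\pi\beta_*\Theta_n)$. Since $\mathcal T$ is invertible, we can define $p=p_n(a,b)$ by requiring
$$
y=y_n+a,\qquad \Theta=\Theta_n-\frac{\ln b}{2\Theta_n}\qquad\text{at }c=c^0(p).\tag{6}
$$
Write $c=c^0(p)+x/n$ and $z=a-(\nabla_c\mu)_*\cdot x$. By Lemma 2, $z$ and $x_2-q_*x_1$ are coordinates. In Sections 4.1 and 4.2 we include the second of these in $\psi$ and enlarge $\mathcal B$ accordingly.

**Proposition 5.** *The map $\mathcal R_n(z,\psi)$ converges to $(G(z),0)$ in $C^3$, jointly in $\psi\in\mathcal B$ and in $(z,a,b)$ in compact sets.*

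*Proof.* All estimates include three derivatives in $(x,a,b)$, and $\tilde O$ allows a factor of a power of $\ln n$. We have $p-p_*=\tilde O(n^{-1/2})$, and so
$$
y=y_n+z+\tilde O(n^{-1/2}),\qquad \Theta=\Theta_n-\frac{\ln b}{2\Theta_n}+\tilde O(n^{-1/2}).
$$
For $|\xi|\le\ln n$ we have $V'(\varepsilon\xi)=\beta\varphi(\xi)(1+\tilde O(n^{-1/2}))$. For larger $|\xi|$, $V'$ is negligible. Since $\int\varphi=\sqrt\pi e^y(1+O(e^y))$,
$$
\frac\sigma\varepsilon=\Theta+\beta\int\varphi+\tilde O(n^{-1/2})=\Theta_n+\frac{\chi}{2\Theta_n},\qquad \chi=e^z-\ln b+o(1).
$$

Let $R(t)=\sigma-\ln V(\sigma+t)$. The substitution $\xi=\Theta_n+v/(2\Theta_n)$ gives
$$
\begin{aligned}
nR(0)&=\Lambda\beta\int_{\sigma/\varepsilon}^\infty\varphi\,d\xi+o(1)\\
&=\frac{\Lambda\beta e^{y-\Theta_n^2}}{2\Theta_n}\int_\chi^\infty e^{-v-v^2/(4\Theta_n^2)}\,dv+o(1)
=e^{z-\chi}+o(1)=b\,\Gamma(z)+o(1).
\end{aligned}
$$

Now $H(\sigma+t)=e^{-R(t)}S(nt+nR(t))$. The function $t+R(t)$ has slope at least $\frac12$, because $V'=O(e^y)\to0$. Put $t_n=(\ln n)^2/n$ and split the integrals in (3) into three parts.

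- For $t\le-t_n$, $H$ is negligible.
- For $|t|\le t_n$ we have $R'=\tilde O(n^{-1/2})$, and so $nR(t)=nR(0)+\tilde O(n^{-1/2})$.
- For $t\ge t_n$ we have $H-1=\tilde O(1/n)$, and this is negligible once $t\ge\varepsilon\ln n$.

Using $\int_{\mathbb R}\big(S(nt+\rho)-\mathbf 1_{t>0}\big)\,dt=\rho/n$, we obtain
$$
I_0=R(0)+\tilde O(n^{-3/2}),\qquad I_1=\tilde O(n^{-2}).
$$
By (3), $x^+=\beta b\,\Gamma(z)(1,q)+o(1)$. Lemma 2 then gives $z^+=G(z)+o(1)$ and $x_2^+-q_*x_1^+=o(1)$. The rescaling involves only polynomial factors, so the error in Proposition 3 remains negligible. ∎

### 4.2. Bistability and Crises

#### 4.2.1. The Cusp

With $w=e^z$ we have
$$
G'=b(w-1)\Gamma,\qquad G''=-b(w^2-3w+1)\Gamma.
$$
So $G$ has one critical point, a minimum at $0$, and at most three fixed points. Its folds of fixed points lie on the curve
$$
a=\ln w+\frac1{w-1},\qquad b=\frac{e^w}{w(w-1)},\qquad w>1.\tag{7}
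$$
The two branches meet at $w_c=(3+\sqrt5)/2$. They enclose the region $\Omega$ in which there are three fixed points $z_-<z_0<z_+$. In $\Omega$ we have $G'(z_0)>1$ and $0<G'(z_+)<1$. On the branch $w>w_c$, the points $z_0$ and $z_+$ merge.

**Theorem 6.** *For every large $n$, equation (1) has a nondegenerate, generically unfolded cusp of periodic orbits at a parameter*
$$
p=p_*+\sqrt{\frac{\ln n}{2\kappa_*n}}\;\Big(\mathcal T^{-1}(0,1)^{\mathsf T}+o(1)\Big).
$$
*Its two fold curves converge to (7), locally uniformly in the coordinates (6). Between them and near the cusp there are two exponentially stable periodic orbits and one saddle.*

*Proof.* Solve the $\psi$-component of the fixed point equation by contraction. What remains is a scalar equation $g_n(z;a,b)=z$, with $g_n\to G$ in $C^3$.

At $w_c$ the equations $G=z$, $G'=1$, $G''=0$ hold. Also $G'''\ne0$ and $\det\partial(G,G')/\partial(a,b)=1/b\ne0$. These are the nondegeneracy and transversality conditions for a cusp [15]. They make the system regular in $(z,a,b)$, so both the solution and the conditions persist for $g_n$. The same determinant gives persistence of the fold curves, parametrised by $z$. The location of the cusp follows from (6).

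Near the cusp all multipliers but one tend to zero. Eliminating $\psi$ from the eigenvalue problem gives $\lambda=h(\lambda)$ for the remaining one, where $h(1)=g_n'$ and $h'=o(1)$ near $1$. Thus $\lambda-1$ has the sign of $g_n'-1$. This is negative at the outer fixed points and positive at the middle one. ∎

#### 4.2.2. Two Crises

In $\Omega$ and on the branch $w>w_c$, let $\hat z<0$ be the other preimage of $z_0$. Every point outside $[\hat z,z_0]$ converges to $z_+$. Fix $a$ and let $b$ cross a value $b_c$ in one of two ways.

- **(i) Boundary crisis.** Here $(a,b_c)\in\Omega$, and $G(0)-\hat z$ changes from positive to negative as $b$ increases. We call $b<b_c$ the *chaotic side*.
- **(ii) Fold on the attracting set.** Here $(a,b_c)$ lies on the branch $w>w_c$, and $G(0)<\hat z$. We call $b>b_c$, where $z_0$ and $z_+$ no longer exist, the *chaotic side*.

The term crisis is from [10]. Case (ii) is called an interior crisis in [9], and it is the intermittency scenario of [22].

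**Theorem 7.** *Both cases occur. In either case, fix $b\ne b_c$ close to $b_c$ and a large compact interval $\mathcal I$. Then the following hold for all large $n$.*

*On the chaotic side, $\mathcal R_n$ has a compact connected attracting set $\mathcal A_n$ with entropy at least $\ln\frac{1+\sqrt5}2$. Its $z$-projection converges to $[G(0),G^2(0)]$ as $n\to\infty$. In case (i), $\mathcal A_n$ is disjoint from the saddle near $z_0$ and the stable fixed point near $z_+$, and the gap $z_0-G^2(0)$ closes as $b\to b_c$. In case (ii), the point at which the fold occurs lies in the interior of $[G(0),G^2(0)]$.*

*On the other side, an open dense subset of $\mathcal I\times\mathcal B$ is attracted to the stable fixed point near $z_+$. Its complement contains a hyperbolic set conjugate to the full two-shift.*

*Proof.* *Existence.* Put $b=e(a+2\lambda/a)$ and $z=2x/a$. Then $G$ becomes $x\mapsto x^2-\lambda+O(1/a)$, together with derivatives. For the quadratic map the quantity corresponding to $G(0)-\hat z$ is $\frac12(1+\sqrt{1+4\lambda})-\lambda$. It decreases through a simple zero at $\lambda=2$. The third fixed point $z_+$ exists because $G<a$. This gives (i) for every large $a$.

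For (ii) take $w=7$ in (7). Then $G(0)=a-e^6/42<-7$. Since $\Gamma(z)<e^z$,
$$
G^2(0)>a-\tfrac1{42}>\ln7=z_0,
$$
and therefore $G(0)<\hat z$.

*Expansion.* The Schwarzian derivative of $G$ is
$$
-\tfrac12(1-w)^2-\frac{w+w^2/2}{(1-w)^2}<0.
$$
If $G(0)\le\hat z$, the critical orbit converges to $z_+$ or lands on $z_0$, and the endpoints of $\mathcal I$ converge to $z_+$. By (P1), every other periodic orbit is repelling. Moreover, each of the intervals $\mathsf L=[\hat z,0]$ and $\mathsf R=[0,z_0]$ covers both under $G$.

*The non-chaotic side.* Here $(a,b)\in\Omega$ and $G(0)<\hat z$. The points that stay in $[\hat z,z_0]$ form an expanding set $K$ conjugate to the one-sided two-shift. All other points converge to $z_+$. For large $n$, an orbit of $\mathcal R_n$ that is not attracted to the stable fixed point must therefore stay near $K\times\mathcal B$. Lemma 4 gives both assertions.

*The chaotic side.* At $b=b_c$ consider the points that have an itinerary in $\mathsf L,\mathsf R$ with no two consecutive $\mathsf R$'s. They form a compact invariant set that avoids $0$ and $z_0$. It is expanding by (P1), and its entropy is at least $\ln\frac{1+\sqrt5}2$. By Lemma 4 it gives a hyperbolic set $K_n$ of $\mathcal R_n$, for $b$ near $b_c$ and $n$ large.

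On this side $G(0)<0<G^2(0)$, and $G(z)<z$ near $G^2(0)$. So a slightly larger interval $I\supset[G(0),G^2(0)]$ is mapped into its interior, and $G^j(I)$ decreases to $[G(0),G^2(0)]$. Then $I\times\mathcal B$ is a trapping region. Its maximal invariant set $\mathcal A_n$ is compact and connected, and projects into an $o(1)$-neighbourhood of $[G(0),G^2(0)]$.

Every point of $K_n$ has $z\ge G(0)-o(1)$. Those with $z>0$ have a predecessor with $z<0$, and so have $z\le G^2(0)+o(1)$. Hence $K_n\subset\mathcal A_n$. Being connected, $\mathcal A_n$ contains a point with $z=0$, and it contains the first two images of that point. This proves convergence of the projection. The remaining assertions follow from $G^2(0)\uparrow z_0$ in case (i), and from $G^2(0)>z_0$ at $b_c$ in case (ii). ∎

### 4.3. A Hénon Limit

We now let the pulse arrive after $u$ has crossed $1$, and lift $u$ almost back to $1$. At this second grazing both integrals in (3) matter.

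**Proposition 8.** *There is a continuous positive function $J$ on an interval $(y_1,\infty)$, whose range contains $(0,100]$, with the following property. For $y>y_1$ there are parameters $p_n(\alpha,y)\to p_*$, affine and nonconstant in $\alpha$, and local coordinates $(X,Y)$ for $c$, in which*
$$
\mathcal R_n(X,Y,\psi)\longrightarrow\big(\mathcal H_{\alpha,J(y)}(X,Y),\,0\big).
$$
*The convergence is in $C^3$ for bounded $(X,Y,\alpha)$ and $\psi\in\mathcal B$. The construction is continuous in $y$, and the convergence is locally uniform in $y$.*

*Proof.* Since $D$ is invertible, we use $(\mu,\vartheta_n)$ as coordinates for $c$. We regard $M_n=I_0/\varepsilon$ and $N_n=I_1/\varepsilon^2$ as functions of $(y,\Theta,p)$.

*Step 1: the inner profile.* Let $U_n(\xi)=\varepsilon^{-1}\ln V(\varepsilon\xi)-\xi$ and $Z_n=\sigma/\varepsilon$. Then $H=e^{-\sigma}V\,S(-\Lambda U_n)$. For bounded $(y,\Theta)$, the integrand in (2) and its derivatives have Gaussian bounds in $\xi$. Hence $U_n$ and $Z_n$ converge with all derivatives. At $p=p_*$ the limits are
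$$
U(\xi)=\Theta-\xi+\beta\int_{-\infty}^\xi\varphi,\qquad Z=\Theta+\beta\int_{\mathbb R}\varphi.
$$

For $y>-\ln(\beta-1)$ put $\xi_g=\sqrt{y+\ln(\beta-1)}$. The function $U$ increases on $(-\xi_g,\xi_g)$ and decreases elsewhere. Its local maximum $W(y,\Theta)=U(\xi_g)$ is nondegenerate. On the curve $W=0$, the only other zero of $U$ is a simple zero $\xi_c<-\xi_g$. Put $M=Z-\xi_c>0$. Differentiation gives
$$
\begin{gathered}
W_\Theta=1,\qquad W_y=\beta\int_{-\infty}^{\xi_g}\varphi_y>0,\qquad M_\Theta=1-\frac1{1-\beta\varphi(\xi_c)}<0,\\
M_y=\beta\int_{\mathbb R}\varphi_y-\frac{\beta}{1-\beta\varphi(\xi_c)}\int_{-\infty}^{\xi_c}\varphi_y.
\end{gathered}
$$

Follow the curve $W=0$. As $y\downarrow-\ln(\beta-1)$, we have $\xi_c\to0$ and $\beta\varphi(\xi_c)\uparrow1$, so $M_y\to-\infty$.

As $y\to\infty$, the function $\varphi(\sqrt y\,\cdot)$ tends to $\mathbf 1_{[-1,1]}$ in $L^1$. Hence $\xi_g\sim\sqrt y$ and $\xi_c\sim(1-2\beta)\sqrt y$, and the last term in $M_y$ decays exponentially. Also
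$$
\int_{\mathbb R}\varphi_y\,d\xi=\int_{-y}^\infty(y+v)^{-1/2}S'(v)\,dv\sim y^{-1/2}.
$$
Therefore
$$
(\xi_g-\xi_c)M_y\to2\beta^2,\qquad \liminf_{y\to\infty}M_y/W_y\ge1.\tag{8}
$$

Let $y_1$ be the largest zero of $M_y$. For $y>y_1$ define
$$
\zeta_0=\frac{M_y}{W_y}>0,\qquad J(y)=\frac{\Delta\beta_*^3}{\kappa_*}\,(\zeta_0-M_\Theta)(\xi_g-\xi_c)M_y>0.\tag{9}
$$
Then $J\to0$ as $y\downarrow y_1$. By (8) and Lemma 2, $\liminf_{y\to\infty}J\ge2\beta_*^5\Delta/\kappa_*>100$.

*Step 2: the second grazing.* Near $\xi_g$ write $S(-\Lambda U_n)=1-S(\Lambda U_n)$. This splits the integrals as
$$
M_n=\tilde M_n-E_0,\qquad N_n=\tilde N_n-E_1,\qquad
E_j=\int(Z_n-\xi)^je^{-\sigma}V\,S(\Lambda U_n)\,d\xi,
$$
where the last integral is over a small neighbourhood of $\xi_g$.

The only layer in $\tilde M_n$ and $\tilde N_n$ is at the simple zero $\xi_c$. Using $U_n$ as the variable of integration there shows that $\tilde M_n\to M$ and $\tilde N_n\to M^2/2$, with all derivatives.

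Let $W_n$ be the local maximum of $U_n$, and put $w=e^{\Lambda W_n}$. In a Morse coordinate $v$ with $U_n=W_n-v^2/\Lambda$,
$$
E_j=\Lambda^{-1/2}w\,B_{n,j},\qquad B_{n,j}=\int g_{n,j}(v/\sqrt\Lambda)\,\frac{e^{-v^2}}{1+we^{-v^2}}\,dv.
$$
Here the amplitudes $g_{n,j}$ converge smoothly. Regarded as functions of $(y,\Theta,p)$ and of an independent variable $w\in[0,1]$, the $B_{n,j}$ converge with all derivatives. At $w=0$ their limits are $B$ and $(Z-\xi_g)B$, where $B=\sqrt{2\pi/|U''(\xi_g)|}$.

Put $\zeta=\Lambda^{1/2}wB$, and restrict to the region in which $\zeta$ lies in a compact subset of $(0,\infty)$. There $w=O(\Lambda^{-1/2})$. Each derivative falling on the prefactor $w$ produces a factor $\Lambda\,dW_n$. Each derivative falling on $B_{n,j}$ produces a factor $O(1)$, or a factor $O(\Lambda)$ together with an extra factor $w$. Hence the differentials in $(y,\Theta,p)$ satisfy
$$
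d^kE_j=\Lambda^{k-1}\Big(\zeta(Z-\xi_g)^j(dW)^{\otimes k}+o(1)\Big),\qquad 0\le k\le3.\tag{10}
$$

*Step 3: a critical fixed point.* Fix $y>y_1$. Since $W_\Theta=1$, the relation
$$
\Lambda W_n=\ln(\zeta/B)-\tfrac12\ln\Lambda
$$
determines $\Theta$ as a smoothly convergent function of $(p,\zeta)$. We solve
$$
\Pi_n(c)=c,\qquad \partial_yM_n=0\tag{11}
$$
for $(p,\zeta)$, where $\partial_y$ is taken at fixed $\Theta$ and $p$.

After substituting $w=\Lambda^{-1/2}\zeta/B$, both equations converge in $C^1$ as functions of $(p,\zeta)$. The limit of the first is equivalent to $(\mu,\vartheta)(c^0(p),p)=0$. The limit of the second is $M_y-\zeta W_y=0$. This triangular system has the regular solution $(p_*,\zeta_0)$. So (11) has a nearby solution, continuous in $y$. Denote its state and parameter by $(\bar c_n,\bar p_n)$.

At this solution (10) gives
$$
\begin{gathered}
\partial_\Theta M_n\to M_\Theta-\zeta_0,\qquad \Lambda^{-1}\partial_y^2M_n\to-\zeta_0W_y^2,\\
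\partial_yN_n\to MM_y-(Z-\xi_g)\zeta_0W_y=(\xi_g-\xi_c)M_y.
\end{gathered}\tag{12}
$$

*Step 4: rescaling.* Displace $(\mu,\vartheta_n)$ from this solution by $x/n^2$, and displace $p$ by $\tilde p/n^2$. Then $y$ changes by $-x_1/n$, $\Theta$ changes by $x_2/(n^2\varepsilon)$, and $\zeta$ changes by $o(1)$. Note that $\varepsilon\Lambda=1/\kappa_*$. By (11) and (12), the increments of $\beta n^2I_0$ and $\beta^2n^2I_1$ tend to $-k_1x_2-k_2x_1^2$ and $-k_3x_1$ respectively, where
$$
k_1=\beta_*(\zeta_0-M_\Theta),\qquad k_2=\frac{\beta_*\zeta_0W_y^2}{2\kappa_*},\qquad k_3=\frac{\beta_*^2}{\kappa_*}(\xi_g-\xi_c)M_y.
$$
The convergence is in $C^3$. Indeed, by (10), all other first derivatives at the base point, all other second derivatives, and all third derivatives are $O(n^{-1/2})$.

Let $\mathbf e=D(1,q_*)^{\mathsf T}$ and $\mathbf e'=D(0,1)^{\mathsf T}$. Then $e_1=1/\beta_*$ and $\det(\mathbf e,\mathbf e')=\Delta$. By (3), the rescaled map converges in $C^3$ to
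$$
x^+=\mathcal T\tilde p-(k_1x_2+k_2x_1^2)\,\mathbf e-k_3x_1\mathbf e'.
$$
Choose $\tilde p=t\,\mathcal T^{-1}\mathbf e$, and put $v=(e_2x_1-e_1x_2)/(\Delta k_3)$. For a constant $\lambda$, the map becomes
$$
x_1^+=e_1t-e_1k_2x_1^2+\lambda x_1+\Delta k_1k_3\,v,\qquad v^+=x_1.
$$
By (9), $\Delta k_1k_3=J(y)$. In the variables $X=e_1k_2x_1-\lambda/2$ and $Y=e_1k_2v-\lambda/2$ this is $\mathcal H_{\alpha,J(y)}$, with $\alpha=e_1^2k_2t+\text{const}$. Proposition 3 transfers the convergence to $\mathcal R_n$. ∎

### 4.4. Bistability with a Strange Attractor

**Theorem 9.** *Fix $y$ such that $J(y)$ is sufficiently small. For every large $n$ there is a set of $\alpha\in[1,3]$ of positive measure for which (1), with $p=p_n(\alpha,y)$, has both a strange attractor carrying an SRB measure and an exponentially stable periodic orbit.*

*Proof.* By Proposition 8 and (P2), $\mathcal R_n$ has an attracting invariant surface. On it the dynamics converges in $C^3$ to the Hénon family. So (P3) gives a strange attractor and its measure. By asymptotic phase, the basin has interior in the full phase space. Suspension gives the attractor and the measure for (1).

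For the periodic orbit, take the same parameter and consider the disc $|c-c^0(p)|\le1/n$. By (3) and (11),
$$
\bar c_n-c^0(p)=\beta\varepsilon M\,(1,q)+o(\varepsilon).
$$
The disc is therefore disjoint from the Hénon region, which has size $O(n^{-2})$ about $\bar c_n$. By Lemma 2, on the disc we have $\mu\sim-\varepsilon M$ and $\vartheta_n=O(\varepsilon)$.

Put $\rho=\sqrt{|\mu|/\kappa}$, which is of order $n^{-1/4}$. From (2), uniformly in $s$,
$$
\ln V(\rho s)=\beta\rho\,\big|[-1,1]\cap(-\infty,s]\big|+o(\rho).
$$
As $\beta>2$, it follows that $\sigma-r\ge\ln V(r)-r\ge\rho/2$ for $r\le2\rho$. There both $H(r)$ and $S(n(r-\sigma))$ are negligible. For $r\ge2\rho$ we have $n\ell(r)\ge\eta\sqrt n$, so $V(r)-V(\delta)$ is negligible.

Thus $H(r)=S(n(r-\sigma))$ on all of $[-\delta,\delta]$, up to a negligible error. To the same accuracy $I_0=0$ and $I_1=\pi^2/(6n^2)$. By Proposition 3, $\mathcal R_n$ maps the product of the disc and $\mathcal B$ into itself as a contraction. Its fixed point gives the stable periodic orbit. ∎

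### 4.5. Fold-Flip and Torus Points

**Theorem 10.** *Fix $\omega\in(0,\pi)$. For every large $n$ there is a parameter at which a periodic orbit of (1) has nontrivial multipliers $+1$ and $-1$. There is another at which an orbit of roughly twice the period has multipliers $e^{\pm i\omega}$. As $n\to\infty$, both parameters tend to $p_*$ and all other nontrivial multipliers tend to zero.*

*Proof.* We work on the invariant surface given by (P2). The multipliers transverse to it tend to zero. Choose a compact interval of $y$ on which $J$ stays close to $1$, with $J<1$ at one end and $J>1$ at the other.

The fixed points of $\mathcal H_{\alpha,J}$ are given by $Y=X$ and $\alpha=X^2+(1-J)X$. This solution for $(Y,\alpha)$ is regular, so it persists for $|X|\le1$. Along it the derivative of the return map has trace $-2X+o(1)$ and determinant $-J(y)+o(1)$. The Poincaré–Miranda theorem in $(X,y)$ gives a point with trace $0$ and determinant $-1$.

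The $X$-coordinates of the period-two orbit of $\mathcal H_{\alpha,J}$ are the roots of
$$
X^2-(1-J)X+(1-J)^2-\alpha=0.
$$
The derivative of the second iterate has trace $4(1-J)^2-4\alpha+2J$ and determinant $J^2$. At $J=1$ and $\alpha=\sin^2(\omega/2)$ the multipliers are $e^{\pm i\omega}\ne1$, so the orbit persists nearby. The same theorem, now in $(\alpha,y)$, gives a point with trace $2\cos\omega$ and determinant $1$. ∎

Theorems 6, 9, 7 and 10 give parts (a), (b), (c) and (d) of Theorem 1 respectively.

## 5. Conclusions

The cusp, both kinds of bistability, both crises, and the fold-flip and torus points found numerically in [9] all occur in the Mackey–Glass equation for every sufficiently large $n$, with the delay close to one decay time. Near $p_*$ they have a single cause: a minimum of the solution grazes the feedback threshold exactly one delay before the solution falls through it. If the resulting pulse arrives slightly early, the return map is $a-b\exp(z-e^z)$ to leading order. If it arrives slightly late, we obtain the orientation-reversing Hénon family with any prescribed $J\in(0,100]$.

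Several questions remain open. In Theorem 7 the attracting sets have positive entropy but are not shown to be transitive. The crises are located only within windows whose width in $b$ tends to zero as $n\to\infty$; related planar transitions are analysed in [7, 8]. Theorem 10 gives the critical multipliers, but the nonlinear coefficients that determine the unfoldings [16] would require corrections to the Hénon limit. We have not treated the subcritical period-doublings of [9]. Finally, continuation in $(\beta,\tau,n)$ could decide whether the cusps of Theorem 6 connect to the one computed at $\beta=2$.
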